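\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}\newcommand{\N}{\mathbb N}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\FF}{\mathbb F}
\newcommand{\rr}{\mathcal R}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}\newcommand{\cU}{\mathcal U}
\newcommand{\bF}{\mathbf F}\newcommand{\bG}{\mathbf G}\newcommand{\sx}{\mathsf x}
\newcommand{\ds}[1]{\langle #1\rangle}
\newcommand{\sm}[1]{\left(\begin{smallmatrix}#1\end{smallmatrix}\right)}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\El}{El}\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ob}{ob}\DeclareMathOperator{\supp}{supp}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
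\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title[Classification of primitive realizations]{Strong shift equivalence and the classification of primitive realizations over dense subrings of the reals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{nonnegative matrix; strong shift equivalence; spectral conjecture; $K_2$}
\subjclass[2020]{Primary 15B48; Secondary 37B10, 19C20}

\begin{abstract}
Let $\rr$ be a dense subring of $\R$. Boyle and Schmieding showed that a matrix $B$ which is shift equivalent over $\rr$ to a primitive matrix is also strong shift equivalent over $\rr$ to one. Assuming only the necessary spectral conditions on $B$, we classify all the primitive matrices strong shift equivalent to $B$, up to strong shift equivalence over $\rr_+$. The classes correspond to the elements of a quotient of $K_2(\rr[t]/(t^L))$, governed by the powers of $B$ with trace zero. In particular, the shift equivalence class of every primitive real matrix of trace zero splits into continuum many strong shift equivalence classes over $\R_+$, while over $\Q$ no such class splits.
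\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our main result is the following. We abbreviate shift equivalence and strong shift equivalence to SE and SSE.

\begin{theorem}\label{main}
Let $\rr$ be a dense subring of $\R$, let $B$ be a square matrix over $\rr$ satisfying the spectral conditions, and let $S=\{n\ge1:\tr B^n=0\}$.

Then $B$ is SSE over $\rr$ to a primitive matrix $A$. For any such $A$, the invariant $A'\mapsto\ob(A,A')$ of Section \ref{proofsec} induces a bijection
\[
\frac{\{\text{primitive matrices SSE over $\rr$ to $B$}\}}{\text{SSE over }\rr_+}
\ \longrightarrow\ \Gamma_S(\rr)/\Sigma(B).
\]
\end{theorem}

The \emph{spectral conditions} are those of Boyle and Handelman \cite{BH91}:
\begin{enumerate}
\item $B$ has a simple eigenvalue $\lambda>0$ exceeding the moduli of the others;
\item $\tr B^n\ge0$ for all $n\geq 1$, and if $\tr B^n>0$ then $\tr B^{nk}>0$ for all $k\geq 1$.
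\end{enumerate}
They hold whenever $B$ is SE to a primitive matrix, and they make $S$ finite and closed under taking divisors. For any positive integer $L$ larger than every element of $S$, the group $\Gamma_S(\rr)$ is the quotient of $K_2(\rr[t]/(t^L))$ by $K_2(\rr)$ and the Dennis--Stein symbols
\[
\ds{at^i,bt^j},\qquad a,b\in\rr,\quad i+j\notin S\cup\{0\}.
\]
Its subgroup $\Sigma(B)$ consists of the classes of the elementary self-equivalences of $I-tB$ over $\rr[t]$ (see Section \ref{backsec}). Neither group involves the order on $\rr$.

The theorem grows out of the Generalized Spectral Conjecture \cite{BH91,BH93}. Its weak form says that a matrix satisfying the spectral conditions is SE to a primitive matrix, and its strong form says the same with SSE. Boyle and Schmieding \cite[Theorem 1.1]{BS1} proved that over a dense subring, if an SE class contains a primitive matrix, then so does each SSE class inside it. Theorem \ref{main} does not need a primitive matrix to start from, so it contains the strong form of the conjecture for dense subrings. Its main content is that it determines \emph{all} the primitive realizations.

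When the trace is positive, $S$ is empty and $\Gamma_S(\rr)$ is trivial. The surjection found in \cite{BS1} then becomes a bijection, and Theorem \ref{bs} gives the following.

\begin{corollary}\label{postrace}
Let $A$ be primitive over $\rr$, with positive trace. The primitive matrices SE over $\rr$ to $A$ are classified up to SSE over $\rr_+$ by the group $\mathrm{NK}_1(\rr)/E(A,\rr)$ of \cite{BS2}.
\end{corollary}

When the trace is zero the answer can be very different, even over $\R$. Let $\Omega^1_\rr$ be the module of absolute K\"ahler differentials. If $\Q\subset\rr$, then $\Gamma_S(\rr)\cong(\Omega^1_\rr)^S$, and we obtain a complete answer to the question of Williams for primitive matrices over a real field.

\begin{theorem}\label{fields}
Let $A$ be primitive over a subfield $\FF$ of $\R$. Consider the primitive matrices SE over $\FF$ to $A$, up to SSE over $\FF_+$.
\begin{enumerate}
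\item If $\tr A>0$ or $\FF$ is algebraic over $\Q$, there is one class.
\item Otherwise, the set of classes has the cardinality of $\FF$.
\item For $\FF=\R$, the classes are in bijection with the quotient of $(\Omega^1_\R)^S$ by the group of tuples
\[
\Big(\sum_\zeta\zeta^n\,\frac{dw_\zeta}{w_\zeta}\Big)_{n\in S},\qquad w_\zeta\in\C^\times,\quad w_{\bar\zeta}=\overline{w_\zeta},
\]
where $\zeta$ runs over the distinct nonzero eigenvalues of $A$.
\end{enumerate}
\end{theorem}

Here is the closest earlier work on the classification.
\begin{itemize}
\item Over dense subrings, Boyle, Kim and Roush \cite{BKR} showed that SSE over $\rr$ implies SSE over $\rr_+$ for positive matrices with one nonzero eigenvalue. They also showed that the positive matrices in a similarity class meet only finitely many classes over $\rr_+$. Theorem \ref{fields}(1) includes the first part of the program proposed there, and \cite[Conjecture 5.1]{B}.\footnote{A passing sentence in \cite[Section 2]{BKR} refers to examples of positive matrices which are SSE over a dense subring but not over its nonnegative part. Read literally, this conflicts with Theorem \ref{main}, by which primitive examples of this kind must have trace zero.}
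\item Over $\Z$, Kim and Roush \cite{KR} and Wagoner \cite{Wa} found primitive matrices of trace zero which are SE but not SSE over $\Z_+$. Wagoner's invariant lies in $K_2$ of the dual numbers, and the idea of seeking an obstruction in such a group is his.
\item The recent preprint \cite{Dec} describes the classes over $\Z_+$ within the SE class of a primitive integer matrix. We do not use it.
\end{itemize}

Our proof uses the positive equivalence of polynomial matrices \cite{BW}, and the truncation of power series factorizations of Kim, Ormes and Roush \cite{KOR}. Section \ref{pertsec} is in the spirit of the path methods of \cite{BKR}. The removal of loops in Section \ref{starsec} is a weighted relative of a construction in \cite{BBG}.

\section{Strong shift equivalence and $K_2$}\label{backsec}

Over a semiring, SSE is the equivalence relation generated by $UV\sim VU$. Matrices $A,A'$ are SE if $AU=UA'$, $VA=A'V$, $UV=A^\ell$ and $VU=(A')^\ell$ for some $U,V$ and $\ell\geq 1$.

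We fix $\rr,B,\lambda,S$ as in Theorem \ref{main}, and put $p=\det(I-tB)$ and $\Lambda_L=\rr[t]/(t^L)$. The letter $L$ always denotes a positive integer larger than every element of $S$. Inequalities between series, or matrices of series, are coefficientwise. Matrices such as $I-tB$ are indexed by positive integers, and are extended by the identity to the \emph{unused} indices. We write $e_{ij}(c)=I+cE_{ij}$. These matrices generate $\El(\Lambda)$, and $\El(\Lambda,J)$ is the normal subgroup generated by those with $c$ in the ideal $J$. A subscript restricts the set of indices.

\begin{theorem}[\cite{BS2}]\label{bs}
Matrices $A,A'$ are SSE over $\rr$ if and only if $U(I-tA)V=I-tA'$ for some $U,V\in\El(\rr[t])$. The SSE classes in the SE class of $A$ are in bijection with a quotient $\mathrm{NK}_1(\rr)/E(A,\rr)$.
\end{theorem}

\subsection*{Presentations}
A \emph{presentation} over $\rr[t]$, $\rr[[t]]$ or $\Lambda_L$ is a matrix $F=I-P$ with $P\ge0$ and $P(0)$ nilpotent. Its graph has an edge of length $k$ from $i$ to $j$ for each $k\in\supp P_{ij}$.

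If $P_{\nu\nu}=0$, we may \emph{eliminate} the vertex $\nu$: clear its column by row operations, and then its row by column operations. This replaces $P_{ij}$ by $P_{ij}+P_{i\nu}P_{\nu j}$ and leaves $\nu$ unused. Every intermediate matrix is a presentation. The reverse step is \emph{insertion}. These steps generate an equivalence relation $\approx$ on polynomial presentations. A \emph{basic move} replaces $F$ by $e_{ij}(c)F$ or $Fe_{ij}(c)$, where $i\ne j$ and $0\le c\le P_{ij}$. The next lemma is a version of results in \cite{BW}.

\begin{lemma}\label{moves}
For polynomial presentations the following hold.
\begin{enumerate}
\item Renumbering vertices, basic moves, and the passage from $I-XY$ to $I-YX$ with $X,Y\ge0$ preserve the $\approx$ class.
\item $I-tA\approx I-tA'$ if and only if $A$ and $A'$ are SSE over $\rr_+$.
\item If $F$ has determinant $p$ and a strongly connected graph, then $F\approx I-tA$ with $A$ primitive.
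\end{enumerate}
\end{lemma}

\begin{proof}
(1) To rename $i$ as $\nu$, insert $\nu$ with $P_{i\nu}=1$, letting it take over all edges out of $i$, and then eliminate $i$. For $XY$ and $YX$, eliminate either block of $\sm{0&X\\Y&0}$. For basic moves write $P=C+P'$ with $C=cE_{ij}$. Eliminating the second block of $\sm{C&P'\\I&0}$ or of $\sm{C&I\\P'&0}$ gives $P$. Eliminating the first gives $(I+C)P'$ or $P'(I+C)$, as required.

(2) ``If'' follows from (1). For the converse, given $P=\sum P_jt^j$, consider the recurrence $x_k=\sum_{j\ge0}P_jx_{k-j}$. Let $P^\sharp$ be the matrix advancing $(x_{k-1},\dots,x_{k-d})$ by one step, where $d\ge\max(1,\deg P)$. It is over $\rr_+$, because $(I-P_0)^{-1}$ is. Storing extra past values only adjoins zero columns, one after another. So the class of $P^\sharp$ over $\rr_+$ is well defined, and for $P=tA$ it is the class of $A$.

It remains to compare $\sm{P&X\\Y&0}$, of degree at most $d$, with $P+XY$. For the former, store $2d$ past values of $x$ and $d$ past values of the last variable $y$. Suppose that on the image of a nonnegative matrix $M$, one coordinate is a fixed $\rr_+$-combination of the others. Let $\pi$ delete that coordinate and let $\iota$ restore it. Then $M=\iota(\pi M)$ is SSE over $\rr_+$ to $\pi M\iota$. This applies in turn, for $j=1,\dots,d$, to the coordinate $y_{k-j}=\sum_lY_lx_{k-j-l}$. The result is $(P+XY)^\sharp$.

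(3) Eliminating either block of $\sm{P_0&P-P_0\\I&0}$ shows that $F\approx I-(I-P_0)^{-1}(P-P_0)$. The latter results from $I-tP^\sharp$ by eliminating all blocks but the first. Elimination preserves the number of strongly connected components containing a cycle, so $P^\sharp$ has just one such component, $A$. Eliminate the other vertices. Then $A$ is irreducible, and the first spectral condition makes it primitive.
\end{proof}

We will often \emph{split} a vertex $o$. Let $\Omega$ consist of $o$ and finitely many unused indices, and choose positive $\delta_k\in\rr$, $k\in\Omega$, with sum $1$. Put
\begin{equation}\label{split}
\Theta=\Big(I+\sum_{k\in\Omega\setminus\{o\}}E_{ko}\Big)\Big(I-\sum_{k\in\Omega\setminus\{o\}}\delta_kE_{ok}\Big)\in\El_\Omega(\rr).
\end{equation}
Then $\Theta P\Theta^{-1}$ is obtained by copying row $o$ and dividing column $o$ in the proportions $\delta_k$. It has the form $XPY$ with $X,Y\ge0$ and $YX=I$, so the $\approx$ class is unchanged. Walks to and from a copy of $o$ have the same lengths as those to and from $o$.

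\subsection*{Symbols}
For a commutative ring $\Lambda$, let $\St(\Lambda)$ be the Steinberg group, with generators $\sx_{ij}(a)$, $i,j\ge0$. The index $0$ is kept in reserve. The kernel $K_2(\Lambda)$ of $\St(\Lambda)\to\El(\Lambda)$ is central.

We recall some facts from \cite[\S9]{Mi}. For a given order of the indices, the upper and lower unitriangular groups lift canonically to $\St(\Lambda)$. The standard element $h_{ij}(a)$ lifts the diagonal matrix with $a$ at $i$ and $a^{-1}$ at $j$, and conjugates the generators as that matrix does. With $h_i=h_{i0}$ and $i\neq j$,
\begin{gather*}
[h_i(a),h_j(b)]=[h_{ij}(a),h_i(b)]=\{a,b\},\\
h_i(a)h_i(b)=\{a,b\}^{\pm1}h_i(ab),\qquad h_j(a)h_{ij}(a)=h_i(a).
\end{gather*}
The Steinberg symbol $\{a,b\}$ is bimultiplicative and skew, and $\{a,a\}=\{a,-1\}$.

When $z=1-ab$ is a unit, the Dennis--Stein symbol is
\[
\ds{a,b}=\sx_{ji}(-b/z)\,\sx_{ij}(-a)\,\sx_{ji}(b)\,\sx_{ij}(a/z)\,h_{ij}(z)^{-1}.
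\]
It equals $\{z,b\}$ if $b$ is a unit, and
\begin{equation}\label{DS}
\begin{gathered}
\ds{a,b}=\ds{b,a}^{-1},\qquad \ds{a,b}\ds{a,c}=\ds{a,b+c-abc},\\
\ds{a,bc}=\ds{ab,c}\ds{ca,b}.
\end{gathered}
\end{equation}
For a nilpotent ideal $J$, the kernel of $K_2(\Lambda)\to K_2(\Lambda/J)$ is generated by the $\ds{a,b}$ with $a\in J$. See \cite[III.5.11]{We}.

Call a set $M$ of positive integers \emph{allowed} if it is closed under addition and disjoint from $S$. For $n\notin S$ the set $n\N=\{n,2n,\dots\}$ is allowed. For $n\ge1$, let $D^n\subset K_2(\Lambda_L)$ be generated by the $\ds{at^i,bt^j}$ with $a,b\in\rr$, $i+j\ge n$ and $i+j\notin S$. Thus $D^{2L}$ is trivial, and $\Gamma_S(\rr)=K_2(\Lambda_L)/K_2(\rr)D^1$.

\begin{lemma}\label{symbols}
Let $M$ be allowed.
\begin{enumerate}
\item If $\supp x+\supp y\subset M\cap[n,\infty)$, then $\ds{x,y}\in D^n$.
\item Let $i+j=n\in M$ and $\supp g\subset M$. Modulo $D^{n+1}$, the symbol $\ds{at^i/(1-g),bt^j}$ equals $\ds{at^i,bt^j}$, and is biadditive in $a,b\in\rr$.
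\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{DS}, $\ds{x,y}=\ds{x,y_0}\ds{x,(y-y_0)/(1-xy_0)}$, and similarly in the first variable. If $y_0$ is the lowest term of $y$, both factors satisfy the hypothesis of (1). Repeating this in each variable proves (1). Removing the lowest term of $at^i/(1-g)$ and applying (1) gives the first claim of (2). The second follows from the first, on taking $y=(b+b')t^j$ and $y_0=bt^j$.
\end{proof}

For $L'>L$, the map $K_2(\Lambda_{L'})\to K_2(\Lambda_L)$ is onto, since the generators lift. By (1) its kernel lies in $D^L$. So $\Gamma_S(\rr)$ does not depend on $L$.

For allowed $M$, let $\cU_M$ be the group of $a\in\Lambda_L$ with $\supp(a-1)\subset M$. Since $\{a,b\}=\ds{(1-a)/b,b}$, we also get
\begin{equation}\label{trivsym}
\{a,b\},\ \{a,-1\}\in D^1\qquad(a,b\in\cU_M).
\end{equation}

\subsection*{Loops}
An \emph{equivalence} from $F$ to $F'$ over $\Lambda$ is a pair $(u,v)$ of elements of $\St(\Lambda)$, written in positive indices, with $uFv=F'$. Here $u,v$ act through their matrices. It is \emph{positive} if it is a composition of elementary operations through presentations. It is a \emph{loop} if $F=F'$.

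Suppose the matrix $(\det F)^{-1}\oplus F$, with the first entry at index $0$, has a lift $\hat F\in\St(\Lambda)$. Over $\Lambda_L$ this holds for all the matrices we meet, by Gaussian elimination. For any choice of lifts, the element $u\hat Fv(\hat F')^{-1}$ of $K_2(\Lambda)$ is multiplicative under composition of equivalences. Hence the \emph{class} of a loop,
\[
\kappa(u,v)=u\hat Fv\hat F^{-1}\in K_2(\Lambda),
\]
is independent of the lift, is multiplicative, and is unchanged when the loop is transported along an equivalence.

We define $\Sigma(B)\subset\Gamma_S(\rr)$ to be the group of classes of loops at $I-tB$ over $\rr[t]$, reduced modulo $t^L$. It depends only on the SSE class of $B$ over $\rr$.

\section{Proof of Theorem \ref{main}}\label{proofsec}

The propositions cited here are proved in the next three sections.

\begin{proof}[Proof of Theorem \ref{main}]
A primitive matrix $A$ SSE to $B$ exists by Proposition \ref{exist}. Let $A'$ be another. By Theorem \ref{bs} there is an equivalence $\gamma$ over $\rr[t]$ from $I-tA$ to $I-tA'$. By Proposition \ref{common} there is a positive equivalence over $\Lambda_L$ from $I-tA'$ back to $I-tA$. Together they form a loop over $\Lambda_L$. Let $\ob(\gamma)$ be its class in $\Gamma_S(\rr)$. By Proposition \ref{vanish}, this does not depend on $L$ or on the positive equivalence.

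As $\gamma$ varies, $\ob(\gamma)$ runs through exactly one coset of $\Sigma(B)$. We define $\ob(A,A')$ to be that coset. Composing equivalences gives
\[
\ob(A,A'')=\ob(A,A')\ob(A',A'').
\]
If $A'$ and $A''$ are SSE over $\rr_+$, then by Lemma \ref{moves} they are joined by a positive equivalence over $\rr[t]$, so $\ob(A',A'')$ is trivial. Proposition \ref{complete} is the converse. Therefore the map in the theorem is well defined and injective. It is surjective by Proposition \ref{range}.
\end{proof}

\section{Positive loops}

Let $F$ be a presentation over $\Lambda_L$, or a matrix with $F(0)=I$. For each order of the indices, Gaussian elimination gives $F=F_-\operatorname{diag}(d_i)F_+$, with $F_-$ and $F_+$ lower and upper unitriangular. The \emph{Gaussian lift} is
\[
\hat F=\tilde F_-\prod_ih_i(d_i)\,\tilde F_+,
\]
where the tildes denote canonical lifts and the product follows the order. Call an operation \emph{triangular} if it adds a multiple of an earlier row or column to a later one. A triangular operation fixes the pivots $d_i$ and carries Gaussian lift to Gaussian lift.

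Here is a first use of these lifts. Let $F=\bigoplus F_k$ and let $w_k$ be units. Let $u$ be the product of the $h_{ii'}(w_k)$, where $i$ runs through block $k$ for each $k$, and the $i'$ are distinct unused indices. Then $u$ commutes with $\tilde F_\pm$, so
\begin{equation}\label{scalar}
\kappa(u,u^{-1})=\prod_k\{w_k,\det F_k\}.
\end{equation}

\begin{lemma}\label{swap}
Let $\hat F_{ij}$ be the Gaussian lift for an order in which $j$ immediately follows $i$, and let $\hat F_{ji}$ be the lift with these two exchanged. Let $\sm{\alpha&\beta\\\beta'&\alpha'}$ be the block at $i,j$ after Gaussian elimination of the earlier indices. Put $\xi=\beta/\alpha$, $\eta=\beta'/\alpha'$ and $z=1-\xi\eta$. Then
\[
\hat F_{ij}=\{\alpha,\alpha'\}\,\ds{\xi,\eta}\,c\,\hat F_{ji},
\]
where $c$ is a product of fixed powers of $\{\alpha,z\}$, $\{\alpha',z\}$ and $\{z,z\}$.
\end{lemma}

\begin{proof}
The pivots at these two places are $(\alpha,\alpha'z)$ in one order and $(\alpha',\alpha z)$ in the other. The lifts agree except in a middle factor, which is respectively
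\[
\sx_{ji}(\beta'/\alpha)h_i(\alpha)h_j(\alpha'z)\sx_{ij}(\xi)
\quad\text{and}\quad
\sx_{ij}(\beta/\alpha')h_j(\alpha')h_i(\alpha z)\sx_{ji}(\eta).
\]
Up to $\{\alpha',z\}^{\pm1}$ and $\{\alpha,z\}^{\pm1}$, these are
\[
h_i(\alpha)h_j(\alpha')\cdot\sx_{ji}(\eta)h_j(z)\sx_{ij}(\xi)
\quad\text{and}\quad
h_j(\alpha')h_i(\alpha)\cdot\sx_{ij}(\xi)h_i(z)\sx_{ji}(\eta).
\]
The parts before the dots differ by $\{\alpha,\alpha'\}$. For the parts after the dots,
\[
\big(\sx_{ij}(\xi)h_i(z)\sx_{ji}(\eta)\big)^{-1}\sx_{ji}(\eta)h_j(z)\sx_{ij}(\xi)
=\ds{\xi,\eta}\,h_i(z)^{-1}h_{ij}(z)h_j(z),
\]
as we see by moving $h_i(z)^{-1}$ to the left and $h_j(z)$ to the right. The last three factors multiply to $\{z,z\}^{\pm1}$.
\end{proof}

\begin{proposition}\label{vanish}
A positive loop over $\Lambda_L$ at a presentation of determinant $p$ has trivial class in $\Gamma_S(\rr)$.
\end{proposition}

\begin{proof}
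It suffices to test against a character $\chi:\Gamma_S(\rr)\to\Q/\Z$, which we write multiplicatively. We will correct the Gaussian lift so that it no longer depends on the order.

Let $\cU$ be the group generated by the $\cU_M$ with $M$ allowed. By \eqref{trivsym}, $\chi\{a,b\}$ is an alternating form on $\cU$. The commutator map $H^2(\cU,\Q/\Z)\to\operatorname{Hom}(\bigwedge^2\cU,\Q/\Z)$ is onto, by the universal coefficient theorem. So there is a central extension $\mathcal E$ of $\cU$ by $\Q/\Z$ with commutator $\chi\{a,b\}^{-1}$. By \eqref{trivsym}, it is abelian over each $\cU_M$.

There is a section $s:\bigcup_M\cU_M\to\mathcal E$ which is a homomorphism on each $\cU_M$. We construct it for $M\subset[n,\infty)$ by downward induction on $n$. For $n=L$ the groups are trivial, and for $n\in S$ there is nothing new to do. For $n\notin S$, first extend $s$ from $\cU_{n\N\setminus\{n\}}$ to $\cU_{n\N}$, using that $\Q/\Z$ is divisible. If $\min M=n$, then $\cU_M$ is the product of $\cU_{n\N}$ and $\cU_{M\setminus\{n\}}$, which meet in $\cU_{n\N\setminus\{n\}}$. So $s$ extends to $\cU_M$. Its value at $(1+at^n)b$, with $b\in\cU_{M\setminus\{n\}}$, is $s(1+at^n)s(b)$, which does not depend on $M$.

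Now let $F=I-P$ be a presentation of determinant $p$. Modulo $t^L$ we have $\sum_k\tr P^k/k=\sum_n\tr B^n\,t^n/n$, so no closed walk has length in $S$. Hence the set $M_i$ of lengths of closed walks at $i$ is allowed, and $d_i\in\cU_{M_i}$ for every order. Put
\[
F^\dagger=\Big(\hat F,\ \prod_is(d_i)\Big)\in(\St(\Lambda_L)\times\mathcal E)\big/\{(k,\chi(k)^{-1}):k\in K_2(\Lambda_L)\}.
\]
In Lemma \ref{swap}, $\xi$ and $\eta$ are supported on lengths of walks from $i$ to $j$ and from $j$ to $i$. So $\supp\xi+\supp\eta\subset M_i\cap M_j$ and $z\in\cU_{M_i}\cap\cU_{M_j}$. Thus $\chi$ kills $\ds{\xi,\eta}$ and $c$. Moreover
\[
s(\alpha)s(\alpha'z)=\chi\{\alpha,\alpha'\}^{-1}s(\alpha')s(\alpha z).
\]
Therefore $F^\dagger$ does not depend on the order.

Each elementary operation is triangular for some order. So a positive loop $(u,v)$ satisfies $uF^\dagger v=F^\dagger$, which says that $\chi(\kappa(u,v))$ is trivial.
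\end{proof}

\section{Perturbations of a presentation}\label{pertsec}

Let $\rho>1/\lambda$ be such that $1/\lambda$ is the only zero of $p$ in $|t|\le\rho$. Let $\cB$ be the Banach algebra of real power series with $\|\sum a_kt^k\|=\sum|a_k|\rho^k<\infty$. The norm of a matrix is the sum of the norms of its entries. The ring $\rr[t]$ is dense in $\cB$.

Let $N=I-P$, with $P\ge0$ over $t\cB$, and let $T_{ij}$ be the set of positive lengths of walks from $i$ to $j$. Call $N$ \emph{mixing} if each $T_{ij}$ is cofinite and $P(1/\lambda)$ has spectral radius $1$. The second condition is automatic if $\det N=p$, since $1/\lambda$ is the first positive zero of $p$. A matrix $E$ is \emph{supported on $T$} if $\supp E_{ij}\subset T_{ij}$ for all $i,j$. Sums and products of such matrices are supported on $T$.

\begin{lemma}\label{robust}
Let $N$ be mixing. There are $W=I-Q$, with $Q\le P$ over $t\rr_+[t]$, and numbers $r\in(1/\lambda,\rho)$ and $c_0,\epsilon>0$ with the following properties. The coefficients of $W^{-1}$ in degree $k$ are $O(r^{-k})$. If $F-N$ is supported on $T$ and has norm less than $\epsilon$, then $Z=I-FW^{-1}$ is supported on $T$, and the coefficient of $t^k$ in $Z_{ij}$ is at least $c_0r^{-k}$ for all $k\in T_{ij}$.
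\end{lemma}

\begin{proof}
The spectral radius of $P(\rho)$ exceeds $1$, and finitely many edges suffice to produce all the sets $T_{ij}$. So we can choose $\theta<1$ and $Q\le\theta P$ over $t\rr_+[t]$, with the same sets $T_{ij}$, such that $Q(\rho)$ has spectral radius greater than $1$. Then $Q(r)$ has spectral radius $1$ for some $r\in(1/\lambda,\rho)$.

Subdivide the edges of $Q$ into edges of length one. The coefficients of $W^{-1}$ become entries of the powers of a primitive matrix with spectral radius $1/r$. So for $k\in T_{ij}$, they lie between two positive multiples of $r^{-k}$. With $E=F-N$,
\[
Z=(P-Q-E)W^{-1}\ge(\theta^{-1}-1)(W^{-1}-I)-EW^{-1}.
\]
The coefficients of $EW^{-1}$ are $O(\|E\|r^{-k})$, because $r<\rho$.
\end{proof}

Fix these data, and let $\cN$ be the set of matrices $F$ over $\rr[t]$ as in the lemma. For $W'=I-Q'$ with $Q'$ over $t\rr_+[t]$, a \emph{$W'$-model} of a matrix $F$ is a presentation
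\[
\begin{pmatrix}I-Y&-X\\-I&W'\end{pmatrix}
\quad\text{with }X,Y\text{ over }t\rr_+[t]\text{ and }F=(I-Y)W'-X.
\]
The second block carries the indices of $F$.

\begin{lemma}\label{models}
Each $F\in\cN$ has $W$-models. They are strongly connected, and lie in a single $\approx$ class, denoted $[F]$. Moreover:
\begin{enumerate}
\item There is an equivalence over $\rr[t]$ from $F$ to one of them. If $I-F\ge Q$ in degrees less than $L$, it is positive modulo $t^L$.
\item If $I-F\ge Q$, then $F\in[F]$.
\item There is $\epsilon'>0$ such that $[e_{ij}(c)F]=[F]=[Fe_{ij}(c)]$ whenever $\|F-N\|<\epsilon'$, $c\in\rr[t]$, $\supp c\subset T_{ij}$ and $\|c\|<\epsilon'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider any pair $(Y,X)$ over $t\rr[t]$ with $F=(I-Y)W'-X$. Fix $m$ larger than the degrees of $Y,F,W'$. Let $X_1$ be the part of $X$ in degrees less than $m$. Adding $X_1$ times the second block row to the first replaces $(Y,X)$ by $(Y+X_1,\,X-X_1+X_1Q')$. After at most $m$ such steps, $X\equiv0$ modulo $t^m$. Then $Y$ is the part of $I-F(W')^{-1}$ in degrees less than $m$, and $X$ is the part of $YQ'$ in degrees at least $m$.

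If we start from a model, these steps consist of basic moves. So all $W'$-models of $F$ lie in one class, which we call $[F;W']$.

For $F\in\cN$, take $W'=W$ and start from the pair $(0,W-F)$, which reduces to $F$ on eliminating the first block. We arrive at a model, since $Z\ge0$. This proves existence, (1) and (2). In any $W$-model, $XW^{-1}=Z-Y$ has no zero row. So $X$ has none, and the graph is strongly connected.

For (3), we may assume $c\ge0$, by separating its positive and negative terms. Put $C=cE_{ij}$ and $e=I+C$. For small $c$ we have $c\le Z_{ij}$, so some model has $c\le Y_{ij}$. A basic row move in the first block makes it a model of $eF$.

For columns, first suppose $\Delta$ is over $t\rr_+[t]$ and $F+\Delta\in\cN$, with $W$-model $(Y,X)$. Then $(Y,X+\Delta)$ is a $W$-model of $F$. Add the first block column, multiplied by $\Delta$, to the second. These basic moves give the $(W-\Delta)$-model $(Y,X+Y\Delta)$ of $F$. Hence $[F;W-\Delta]=[F;W]$. Now
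\[
[F;W]=[F;W-C]=[Fe;W-QC]=[Fe;W].
\]
The middle equality is a basic column move in the second block, since $(W-C)e=W-QC$. The outer ones hold because $F+C$ and $Fe+QC$ lie in $\cN$.
\end{proof}

Next we need some facts about congruence subgroups over $\cB$. Put $z_{ij}(a,b)=e_{ji}(b)e_{ij}(a)e_{ji}(-b)$.

\begin{lemma}\label{group}
Let $n\ge3$, $K\ge1$ and $G=\{g\in\SL_n(\cB):g\equiv I\bmod t^{2K}\}$.
\begin{enumerate}
\item $G$ is contractible and locally path connected.
\item Each $g$ near $I$ is a product of a fixed number of matrices $z_{ij}(a,b)$ with $b\in\{0,1\}$, where $a\in t^{2K}\cB$ depends continuously on $g$ and vanishes at $g=I$. Hence such matrices generate $G$, and $\El_n(\rr[t],t^{2K})$ is dense in $G$.
\item Through evaluation at $1/\lambda$, $G$ acts transitively on the rays in $\R^n$, with path connected stabilizers.
\item Suppose $F,N$ over $\cB$ have determinant $p$, are congruent modulo $t^{2K}$, and have the same left null line at $1/\lambda$. Then $F^{-1}N$ lies in $G$ and depends continuously on $F$.
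\end{enumerate}
\end{lemma}

\begin{proof}
(1) The homotopy $g(t)\mapsto g(st)$, $0\le s\le1$, preserves the balls about $I$.

(2) Gaussian elimination reduces us to diagonal matrices. For these, use
\[
z_{12}(a,1)=e_{21}\big(\tfrac{-a}{1-a}\big)\operatorname{diag}\big(1-a,\tfrac1{1-a}\big)\,e_{12}\big(\tfrac a{1-a}\big).
\]

(3) The same factorization works near $I$ in $\SL_n(\R)$. Replacing each $a$ by $a(\lambda t)^{2K}$ gives a continuous local section of the evaluation map. So evaluation is onto, and $G$ is a fiber bundle over the sphere of rays, with the stabilizer as fiber. The group $G$ is path connected and the sphere is simply connected, so the fiber is path connected.

(4) The zero of $p$ at $1/\lambda$ is simple, so the null spaces are lines. The rows of $\operatorname{adj}F(1/\lambda)$ are left null vectors, so $(\operatorname{adj}F)N$ vanishes at $1/\lambda$. Division by $1-\lambda t$ is a bounded operator on the elements of $\cB$ vanishing there, and $p/(1-\lambda t)$ is a unit of $\cB$.
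\end{proof}

Let $\cC$ be the ring of sequences in $\rr[t]$ which converge in $\cB$, with two sequences identified if they eventually agree. A bar denotes the limit. Let $\mathcal X$ be the set of matrices $\bF=(F_m)$ over $\cC$ with limit $N$ and with $F_m\in\cN$ for large $m$. Write $\bF\sim\bF'$ if $[F_m]=[F'_m]$ for large $m$.

\begin{proposition}\label{rigid}
Let $\bF\in\mathcal X$. Let $\Omega$ be a set of at least three vertices of $N$, and suppose $T_{ij}$ contains all integers $\ge K$ for $i,j\in\Omega$. Put $\bG=\El_\Omega(\cC,t^{2K})$.
\begin{enumerate}
\item If $U\in\bG$ and $\bar U=I$, then $U\bF\sim\bF\sim\bF U$.
\item Suppose $\Omega$ contains all the vertices, $\det N=p$, and $\ell\ne0$ is a left null vector of $N(1/\lambda)$. If $U,V\in\bG$, $\bar UN\bar V=N$, and $\ell\bar U(1/\lambda)$ is a positive multiple of $\ell$, then $U\bF V\sim\bF$.
\end{enumerate}
\end{proposition}

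\begin{proof}
We use two facts about an ideal $J$ of a commutative ring $\Lambda$, valid for $n\ge3$ \cite{V}. The group $\El_n(\Lambda,J)$ is generated by the $z_{ij}(a,b)$ with $a\in J$, $b\in\Lambda$. Also $[\El_n(\Lambda),\GL_n(\Lambda,J)]=\El_n(\Lambda,J)$, where $\GL_n(\Lambda,J)$ consists of the invertible matrices congruent to $I$ modulo $J$.

Consider words in the $e_{ij}(c)$ with $i,j\in\Omega$ and $c\in t^K\cC$. Call such a word \emph{$\eta$-short} if every subword has limit within $\eta$ of $I$. By Lemma \ref{models}(3), there is $\eta_0$ such that multiplying an element of $\mathcal X$ on both sides by $\eta_0$-short words preserves $[F_m]$ for large $m$. We claim:

\smallskip\noindent
$(*)$ \emph{Given $\eta$ and $b\in\cC$, the matrix $z_{ij}(a,b)$ is given by an $\eta$-short word whenever $a\in t^{2K}\cC$ and $\|\bar a\|$ is small enough.}
\smallskip

Write $z_{ij}(a,b)=I+avw$, where the column $v$ and the row $w$ depend only on $b$, vanish outside $\{i,j\}$, and satisfy $wv=0$. Write $a=t^{2K}a'$, and write $1=\sum\delta_l$ with small positive $\delta_l\in\rr$. Then $z_{ij}(a,b)$ is the product of the $I+v_lw'$, where $v_l=\delta_lt^Kv$ and $w'=t^Ka'w$. Using a third index of $\Omega$, each factor is the commutator of $\sm{I&v_l\\0&1}$ and $\sm{I&0\\w'&1}$. Choosing first the $\delta_l$ and then $\bar a$ small proves $(*)$.

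(1) Let $G$ be the group of Lemma \ref{group} on the indices $\Omega$, and let $\bG_0$ be the kernel of the limit map $\bG\to G$. Let $H\subset\bG_0$ be the subgroup of those $U$ for which (1) holds for all $\bF\in\mathcal X$. It contains every element of $\bG_0$ given by an $\eta_0$-short word. Let $J$ be the ideal of elements of $t^{2K}\cC$ with limit $0$. By $(*)$, $H$ contains $\El_\Omega(\cC,J)$, and hence $[\bG,\bG_0]$. So $H$ is normal in $\bG$.

For $g\in G$ near $I$, factor $g$ as in Lemma \ref{group}(2) and lift the parameters to $t^{2K}\cC$. This gives an element $\sigma(g)\in\bG/H$. A product of boundedly many sufficiently short words is $\eta_0$-short. So by $(*)$, on some neighborhood of $I$, $\sigma$ is independent of the lifts and is a local homomorphism. Since $G$ is simply connected, $\sigma$ extends to a homomorphism $G\to\bG/H$ \cite[Chapter II, \S VII]{Ch}.

By $(*)$ again, $\sigma(\bar z)=zH$ for $z=z_{ij}(a,b)$ when $\bar a$ is small enough in terms of $b$. These elements generate $\bG$, because $z_{ij}(a,b)$ is additive in $a$. Thus $\sigma(\bar U)=UH$ for all $U\in\bG$, and so $H=\bG_0$.

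(2) By Lemma \ref{group}(3), $\bar U=g_k\cdots g_1$, where the $g_l$ fix the ray of $\ell$ and are as near $I$ as we like. By Lemma \ref{group}(4), each $g_l'=(g_lN)^{-1}N$ lies in $G$ and is also near $I$. Lift $g_l,g_l'$ to elements $U_l,V_l$ of $\bG$ given by $\eta_0$-short words. The map $\bF\mapsto U_l\bF V_l$ preserves $\mathcal X$ and each $\sim$ class. Finally $U$ and $V$ differ from $U_k\cdots U_1$ and $V_1\cdots V_k$ by elements of $\bG_0$, to which (1) applies.
\end{proof}

We can now construct the primitive matrices required by the theorem.

\begin{proposition}\label{exist}
$B$ is SSE over $\rr$ to a primitive matrix.
\end{proposition}

\begin{proof}
We first build a mixing presentation with determinant $p$. Choose $\mu\in(0,1)$ with $\mu\lambda$ larger than the moduli of the other eigenvalues, and take $\rho<1/(\mu\lambda)$. Let $a_n=1$ for $0\le n<K$ and $a_n=\mu^n$ for $n\ge K$. Put $\beta_n=\tr B^n-(1-a_n)\lambda^n$. For large $K$, we have $\beta_n=0$ on $S$ and $\beta_n>0$ off $S$. Also $\beta_n=O((\mu\lambda)^n)$. Define $\phi\in\cB$ by
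\[
1-\phi=(1-\lambda t)\exp\sum_{n\ge1}a_n\lambda^nt^n/n .
\]
Then $\phi'$ is the product of this exponential and $\sum_{n\geq 1}(a_{n-1}-a_n)\lambda^nt^{n-1}$. So $\phi\ge0$, its support is the set of integers $\ge K$, and $1-\phi$ is mixing.

We claim there is a finite product $b$ of factors $1-ct^n$, with $c\in\rr_+$ and $c\rho^n<1$, such that
\[
\psi=\sum_{n\ge1}\beta_nt^n/n+\log b
\]
vanishes modulo $t^K$ and has norm as small as we like. Choose $n_0\ge K$ so that the tail of the sum beyond $n_0$ is small. Start with $b=1$, and treat the $n\le n_0$ outside $S$ in increasing order. When $n<K$ is reached, $\psi\equiv0$ modulo $t^n$ and $e^{-\psi}\equiv p/b$ modulo $t^K$. So the coefficient $\psi_n$ lies in $\rr$. Write $\psi_n$, or for $n\ge K$ a close approximation to it, as a sum of very small positive $c\in\rr$. Multiply $b$ by the corresponding factors. Apart from degree $n$, this changes $\psi$ only in degrees $2n,3n,\dots$, which lie outside $S$, and by an arbitrarily small amount in norm. So the coefficients still to be treated stay positive. This proves the claim.

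Now $p/b=(1-\phi)e^{-\psi}$. Lemma \ref{robust}, applied to $1-\phi$, gives $p/b=(1-Z)(1-Q)$. Here $Z\in t^K\rr[[t]]$ converges beyond $1/\lambda$, and has coefficients at least $c_0r^{-k}$ for $k\ge K$. Let the $q_i$ be $Q$ and the monomials $ct^n$ from $b$. Each $1/(1-q_i)$ has coefficients $O(r^{-k})$. So for small positive $\delta\in\rr$, the series
\[
f_0=Z-\sum_i\delta^2t^{2K}/(1-q_i)
\]
is positive in all degrees $\ge K$. Take a vertex with loop $f_0$. Join it in both directions, by entries $\delta t^K$, to vertices with loops $q_i$. After decreasing $\rho$, this is a mixing presentation $N$, with determinant $(1-Z)\prod(1-q_i)=p$.

By splitting, we may assume that $N$ has size $n\ge3$, at least that of $B$. Now choose $K$ so that every $T_{ij}$ contains all integers $\ge K$. Modulo $t^{2K}$, the matrix $N(I-tB)^{-1}$ is elementary, since it has determinant $1$ and constant term $I$. Hence some $F\in\El_n(\rr[t])(I-tB)$ is congruent to $N$ modulo $t^{2K}$. By Lemma \ref{group}(3),(4), $gFg'=N$ for some $g,g'\in G$. Approximating $g$ and $g'$ by Lemma \ref{group}(2), we find a matrix in $\cN$ equivalent to $I-tB$. Lemmas \ref{models}(1) and \ref{moves}(3) and Theorem \ref{bs} finish the proof.
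\end{proof}

\begin{proposition}\label{range}
Let $A$ be primitive, with $\det(I-tA)=p$. Every element of $\Gamma_S(\rr)$ is $\ob(\gamma)$ for an equivalence $\gamma$ over $\rr[t]$ from $I-tA$ to some $I-tA'$ with $A'$ primitive.
\end{proposition}

\begin{proof}
Choose $K$ with $A^K$ positive. Represent the given element by $k\in K_2(\Lambda_{2K})$, and lift $k$ to a word $u\in\St(\rr[t])$ in positive indices. Splitting does not change $K$. So we may assume that $A$ has at least three vertices, including all indices in $u$. Put $N=I-tA$.

The matrix of $u$ lies in $G$. By Lemma \ref{group}(2), we can change the lift $u$ so that $F=uN$ lies in $\cN$. Modulo $t^{2K}$, $(u,1)$ is a loop at $N$ with class $k$. By Lemmas \ref{models}(1) and \ref{moves}(3), there is an equivalence from $F$ to some $I-tA'$, with $A'$ primitive, which is positive modulo $t^{2K}$. Let $\gamma$ be the composition of the two.
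\end{proof}

\section{Completeness of the invariant}\label{starsec}

We will bring two primitive matrices to the same power series presentation, and then apply Proposition \ref{rigid} to polynomial approximations.

Let $\cO$ be the ring of series in $\rr[[t]]$ with radius of convergence greater than $1/\lambda$. A sequence in $\rr[t]$ converges \emph{strongly} if it converges $t$-adically, and also in norm for some $\rho>1/\lambda$. Such sequences, up to eventual equality, form a ring $\cC^s$. Their limits lie in $\cO$, and $\cC^s/t^m\cC^s=\Lambda_m$.

A \emph{forward move} on a presentation $F=I-P$ over $\cO$ is a renumbering, an insertion, a basic move, or a clearing. To \emph{clear} a part $b$ of $P_{ij}$, where $i\neq j$ and $0\le b\le P_{ij}$, is to pass to
\[
e_{ij}\Big(\frac b{1-P_{jj}}\Big)F\ \ \text{(pivot $j$)}
\qquad\text{or}\qquad
Fe_{ij}\Big(\frac b{1-P_{ii}}\Big)\ \ \text{(pivot $i$)}.
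\]
The first subtracts $b$ from $P_{ij}$ and adds $bP_{jk}/(1-P_{jj})$ to $P_{ik}$ for $k\ne j$. The second is the transposed operation. We require the loop at the pivot to have value less than $1$ at $1/\lambda$. Below this is automatic, since our presentations have determinant $p$ and are strongly connected. Forward moves are positive equivalences over $\cO$.

\begin{lemma}\label{approx}
A sequence of forward moves from $I-tA$ to $N$ is the limit of an equivalence over $\cC^s$ from $I-tA$ to a matrix $\bF=(F_m)$. Here $F_m$ is a presentation on the vertices of $N$, and $F_m\approx I-tA$.
\end{lemma}

\begin{proof}
Suppose $F_m=I-P^{(m)}$ converges strongly to $I-P$, with $P^{(m)}\equiv P$ modulo $t^{2d_m}$ and $d_m\to\infty$. We imitate one move. A renumbering is done exactly, as in Lemma \ref{moves}. For a basic move or an insertion, truncate the multiplier, or the new row and column, below degree $d_m$. The result is a legal move on $F_m$. To clear $b$ with pivot $j$, let $b_m$ be its truncation, and apply in turn the basic row moves with multipliers $b_m(P^{(m)}_{jj})^k$, $0\le k<m$. The sum of these multipliers converges strongly to $b/(1-P_{jj})$. Columns are treated in the same way.
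\end{proof}

Call a series \emph{full} if it is nonnegative, has no constant term, and is positive in all large degrees. A \emph{star} is a presentation over $\cO$ with determinant $p$, of the following form. There is a \emph{hub} $o$, with $P_{oo}=f_0$. Each other vertex $i$ has a \emph{petal} $P_{ii}=q_i$ and \emph{spokes} $P_{oi}=x_i$, $P_{io}=y_i$. All these series are full, and the other entries vanish. The \emph{type} of the star is $(f;q_1,q_2,\dots)$, where
\[
f=f_0+\sum_i\frac{x_iy_i}{1-q_i},\qquad\text{so that}\qquad p=(1-f)\prod_i(1-q_i).
\]
We call $f$ the \emph{hub series}.

By clearing with pivot $i$, we can \emph{shrink} $x_i$ or $y_i$ to any smaller full series over $\rr$. This increases $f_0$ and preserves the type. So two stars of the same type can be shrunk to the same star.

Suppose $q_i=g+ab$, with $g$ full and $a,b\ge0$ nonzero in $\cO$. The \emph{$(a,b)$-division} of the petal is the following sequence of moves. Insert a vertex $\nu$ with $P_{i\nu}=a$ and $P_{\nu i}=b$. Then clear both of these entries with pivot $i$. The result is a star with petal $g$ at $i$ and petal $ab/(1-g)$ at $\nu$. The spokes of $\nu$ are $x_ia/(1-g)$ and $by_i/(1-g)$.

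\begin{lemma}\label{extract}
Let $s$ be a member of the type of a star. Let $g\le s$ be a full series over $\rr$, with $g\le s/2$ in all large degrees. Forward moves lead to a star whose type has $s$ replaced by $(s-g)/(1-g)$, and has one more petal, $g$.
\end{lemma}

We call this \emph{extracting} $g$ from $s$.

\begin{proof}
For a petal, use the $(s-g,1)$-division. Suppose $s=f$. Shrink the $x_i$ until $\sum x_iy_i/(1-q_i)$ is at most $f/4$ and vanishes in the degrees where $g\le f/2$ fails. Then $h=f_0-g$ is full. Insert $\nu$ with $P_{\nu o}=1$, $P_{o\nu}=h$ and $P_{i\nu}=y_i$, which leaves $P_{oo}=g$ and $P_{io}=0$. Clear each $P_{oi}$ with pivot $o$, which gives $P_{\nu i}=x_i/(1-g)$. Finally add row $o$ to row $\nu$, which gives $P_{\nu o}=g$ and $P_{\nu\nu}=h$. This is a star with hub $\nu$, and its hub series is determined by the determinant.
\end{proof}

\begin{proposition}\label{common}
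Let $A,A'$ be primitive over $\rr$, with $\det(I-tA)=\det(I-tA')=p$. After splitting vertices, forward moves lead from $I-tA$ and from $I-tA'$ to the same star. We can arrange that each positive integer outside $S$ lies in the support of a petal.
\end{proposition}

\begin{proof}
\emph{Reaching a star.} Split each vertex of $A$ into three. For all $i,j$ and all large $d$, there is now a walk of length $d$ from $i$ to $j$ whose interior avoids $i$. Make basic row moves along such walks, each using only a proper part of one monomial. In this way every $P_{ij}$ acquires two consecutive powers of $t$, so every $P_{jj}/(1-P_{jj})$ is full. Next, for each $i\neq j$, clear a proper part of one monomial of $P_{ij}$ with pivot $j$. This makes all entries full. Choose a hub, and clear the off-diagonal entries among the other vertices in the order of Gaussian elimination. This gives a star. Do the same for $A'$.

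\emph{Matching low degrees.} Let the two types be $(s_0;s_1,\dots)$ and $(s_0';s_1',\dots)$. Choose $\rho>1/\lambda$ so that every petal has value less than $1$ at $\rho$. We repeatedly extract the same series on both sides and set it aside, keeping the names $s_i,s_j'$ for the remainders. Thus $\prod(1-s_i)=\prod(1-s_j')$ at all times.

At the start of stage $n=1,2,\dots$, all the $s_i$ and $s_j'$ vanish modulo $t^n$. Their coefficients of $t^n$ therefore have the same sum on both sides. So they are the row and column sums of a matrix $(c_{ij})$ over $\rr_+$. For each pair $(i,j)$ in turn, extract $g=c_{ij}t^n+e$ from both $s_i$ and $s_j'$. Here $e$ is a full series over $\rr$, vanishing modulo $t^{n+1}$. If this is the $m$th extraction overall, we take $e\le2^{-m-1}\min(s_i,s_j')$. At the end of the stage, all remainders vanish modulo $t^{n+1}$.

An extraction factors $1/(1-s)$ as $1/(1-g)$ times the corresponding series for the remainder. So all remainders of an original petal $q$ are at most $1/(1-q)$, and have coefficients $O(\rho^{-k})$ uniformly. For the same reason, every $g$ extracted from a petal has $g(\rho)<1$.

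However, some extracted $g$ has $g(\rho)>1$. Otherwise, fix $\rho'\in(1/\lambda,\rho)$. At stage $n$ we would have $g(\rho')\le(\rho'/\rho)^n$, and each stage has the same number of extractions. Then $1/p=\prod_g1/(1-g)$ would converge at $\rho'$, which is false.

Such a $g$ is extracted from both hub series. By the Perron--Frobenius theorem, applied to a truncation of $g$, both remainders have coefficients at least $cr^{-k}$ for all large $k$, where $c>0$ and $r<\rho$. At the start of any later stage $n$, this bound still holds for large $k\ge n$ with $c/2$ in place of $c$, by the choice of the $e$. So at the start of some stage,
\[
\sum_{j\ge1}s_j'\le s_0/2\qquad\text{and}\qquad\sum_{i\ge1}s_i\le s_0'/2.
\]

\emph{Matching the rest.} Stop there. Extract $s_1',s_2',\dots$ from $s_0$, and extract $s_1,s_2,\dots$ from $s_0'$. The two stars now have the same petals, and hence the same hub series. Renumber and shrink to make them equal.

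For the last claim, extract from each member $s$ of the type a series $g\le s/2$ with the same support. The support of the remainder is the semigroup generated by $\supp s$. For the hub do this twice, so that this semigroup is also the support of a petal. Since $-\log p=\sum_s-\log(1-s)$, these semigroups cover the complement of $S$.
\end{proof}

\begin{proposition}\label{complete}
Let $A,A'$ be as in Proposition \ref{common}. Suppose $\gamma$ is an equivalence over $\rr[t]$ from $I-tA$ to $I-tA'$, with $\ob(\gamma)$ trivial. Then $A$ and $A'$ are SSE over $\rr_+$.
\end{proposition}

\begin{proof}
Let $N$ be the star of Proposition \ref{common}, and let $\bF,\bF'$ be the two approximations from Lemma \ref{approx}. Composing with $\gamma$, we get an equivalence $(u,v)$ over $\cC^s$ from $\bF$ to $\bF'$. Its limit is a loop at $N$ with trivial class in $\Gamma_S(\rr)$.

Choose $K$ so that the hub loop $f_0$ is positive in all degrees $\ge K$. Then $K$ exceeds every element of $S$. Let $\kappa\in K_2(\rr)D^1$ be the class of the loop in $K_2(\Lambda_{2K})$.

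\emph{Step 1: the sign.} Let $\ell$ be the left null vector of $N(1/\lambda)$ with hub coordinate $1$. Then $\ell\bar u(1/\lambda)=\sigma\ell$ with $\sigma\ne0$. If $\sigma<0$, compose with the loop at $\bF$ which conjugates by the scalar $-1$ on all vertices. By \eqref{scalar} and \eqref{trivsym}, its class $\{-1,p\}$ lies in $D^1$. So we may assume $\sigma>0$. Multiplying $u$ by an element of $K_2(\rr)$, we may also assume $\kappa\in D^1$.

\emph{Step 2: making $\kappa$ trivial.} Suppose a petal is $q_i=g+ab$, with $g$ full. Apply the $(a,b)$-division on one side and the $(ab,1)$-division on the other, and shrink the results to a common star. Update $N,\bF,\bF'$ and $(u,v)$ by Lemma \ref{approx}. We call this a \emph{twist}. It only increases $f_0$. It never adds a multiple of the hub row to another row, so it preserves $\sigma$.

To find its effect on $\kappa$, use Gaussian lifts with the hub last. The insertion is triangular for the order $\nu,i,\dots$, and all later moves are triangular for the order $i,\nu,\dots$. So only the change of order contributes. In Lemma \ref{swap}, the quantities $\alpha=1-g$, $\alpha'=1$ and $z$ are the same on both sides. Hence $\kappa$ is multiplied by
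\[
\Big\langle\frac{-a}{1-g},-b\Big\rangle\Big\langle\frac{-ab}{1-g},-1\Big\rangle^{-1}
=\Big\langle\frac a{1-g},b\Big\rangle
\]
or by its inverse. The equality is the last relation in \eqref{DS}. We can obtain either exponent by exchanging the two sides.

Suppose $\kappa\in D^n$. If $n\in S$, then $D^n=D^{n+1}$. Otherwise choose a petal with $n$ in its support. Every element of $\rr$ is an integer combination of at most two arbitrarily small positive elements. So by Lemma \ref{symbols}(2), $\kappa$ is congruent modulo $D^{n+1}$ to a product $\prod_l\ds{a_l,b_l}^{k_l}$, with $k_l\in\Z$, of the following kind. The $a_l,b_l$ are positive monomials, each $a_lb_l$ has degree $n$, and $\sum_la_lb_l$ is strictly less than the degree $n$ term of the petal.

For each $l$, make $|k_l|$ twists with $(a_l,b_l)$. Make the first at the chosen petal. Make each later one at the petal just created, which is $a_lb_l$ plus a full series. The support of a petal generates an allowed set, so Lemma \ref{symbols}(2) applies to each twist. With the appropriate exponents, we reach $\kappa\in D^{n+1}$. The supports of the original petals are unchanged. After finitely many rounds, $\kappa=1$.

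The star $N$ is now fixed. Choose $K'\ge K$ so that all its sets $T_{ij}$ contain every integer $\ge K'$.

\emph{Step 3: congruences.} Let $k$ be a new index. For a column $w$ put $\mathsf c(w)=\prod_i\sx_{ik}(w_i)$, and for a row $w$ put $\mathsf r(w)=\prod_j\sx_{kj}(w_j)$. Since $\sx_{ij}(a)=[\sx_{ik}(a),\sx_{kj}(1)]$, we can write $v$ as a word in such elements. Let $\bF^*$ be a polynomial inverse of $\bF$ modulo $t^{2K'}$. As matrices,
\[
\bF\,\mathsf c(w)=\mathsf c(\bF w)\,\bF,\qquad \bF\,\mathsf r(w\bF^*\bF)=\mathsf r(w\bF^*)\,\bF.
\]
Replace each $\mathsf r(w)$ in $v$ by $\mathsf r(w\bF^*\bF)$, to get a word $v_1$ congruent to $v$ modulo $t^{2K'}$. The displayed identities give a word $u_1$ with $\bF v_1=u_1\bF$. Each of its letters fixes $\ell$ in the limit at $1/\lambda$.

By the Steinberg relations, a word avoiding $k$ with matrix $g$ conjugates $\mathsf c(w)$ to $\mathsf c(gw)$, and $\mathsf r(w)$ to $\mathsf r(wg^{-1})$. So $u_1$ reduces to $\hat Nv\hat N^{-1}$ in $\St(\Lambda_{2K})$, and $uu_1$ reduces to $\kappa=1$. The kernel of $\St(\Lambda)\to\St(\Lambda/J)$ is normally generated by the $\sx_{ij}(a)$ with $a\in J$. Hence the matrices $U$ of $uu_1$ and $V$ of $v_1^{-1}v$ satisfy
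\[
\bF'=U\bF V,\qquad U\in\El_n(\cC^s,t^{2K}),\qquad V\in\El_n(\cC^s,t^{2K'})
\]
for large $n$, and $\ell\bar U(1/\lambda)=\sigma\ell$. Since $\bF\equiv\bF'$ modulo $t^{2K'}$, we also have $U\equiv I$ modulo $t^{2K'}$. Only finitely many sequences are involved, so for $\rho$ near $1/\lambda$ we may replace $\cC^s$ by $\cC$.

\emph{Step 4: conclusion.} Write $U\oplus I_n=U_1U_2$, with $U_1=U\oplus U^{-1}$ and $U_2=I_n\oplus U$. By the relative Whitehead lemma, $U_1\in\El_{2n}(\cC,t^{2K'})$. By Lemma \ref{group}(2), some $U_3\in I_n\oplus\El_n(\cC,t^{2K'})$ has the same limit as $U_2$. Replace $U_1,U_2$ by $U_1U_3$ and $U_3^{-1}U_2$, so that $\bar U_2=I$.

Let $\Omega$ consist of the hub and all indices up to $2n$ which are not vertices of $N$. Then $U_2\in\El_\Omega(\cC,t^{2K})$. Split the hub over $\Omega$, conjugating all our matrices by the matrix $\Theta$ of \eqref{split}. This preserves the relative elementary groups just named, the number $\sigma$, and the $\approx$ classes of $F_m$ and $F'_m$.

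Now $N$ is mixing on $2n$ vertices. Every $T_{ij}$ contains all integers $\ge K'$, and for $i,j\in\Omega$ it contains all integers $\ge K$. By $t$-adic convergence, $\bF$ and $\bF'$ lie in $\mathcal X$. The two parts of Proposition \ref{rigid} give
\[
\bF\sim U_2\bF\sim U_1U_2\bF V=\bF'.
\]
Again by $t$-adic convergence, $I-F_m\ge Q$ and $I-F_m'\ge Q$ for large $m$. So Lemma \ref{models}(2) gives $I-tA\approx F_m\approx F'_m\approx I-tA'$, and Lemma \ref{moves}(2) applies.
\end{proof}

\section{Proof of Theorem \ref{fields}}

For a commutative $\Q$-algebra $\rr$, Maazen and Stienstra \cite{MS} give a natural isomorphism
\[
K_2(\Lambda_L)/K_2(\rr)\cong\ker(\Omega^1_{\Lambda_L}\to\Omega^1_\rr)/d(t\Lambda_L),\qquad
\ds{a,b}\mapsto\log(1-ab)\frac{db}b ,
\]
where the division by $b$ is formal. Each element on the right is uniquely represented by a sum $-\sum_{n=1}^{L-1}\omega_nt^n/n$ with $\omega_n\in\Omega^1_\rr$. The image of $\ds{at^i,bt^j}$ lies in degrees divisible by $i+j$, and the image of $\ds{at^n,b}$ begins with $-t^na\,db$. So $D^1$ corresponds to the sum of the components with $n\notin S$. Thus
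\begin{equation}\label{forms}
\Gamma_S(\rr)\cong(\Omega^1_\rr)^S,\qquad\{1-\zeta t,w\}\mapsto(\zeta^n\,dw/w)_{n\in S}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{fields}]
Over a field, SE and SSE coincide. By Theorem \ref{main} with $B=A$, the classes correspond to $(\Omega^1_\FF)^S/\Sigma(A)$. In case (1), $S$ is empty or $\Omega^1_\FF=0$.

The matrix $I-tA$ is invertible over the Euclidean ring $\FF[t,1/p]$. So $\Sigma(A)$ lies in the image of $K_2(\FF[t,1/p])$. Pass to the algebraic closure $\bar\FF$, noting that $\Omega^1_\FF$ embeds in $\Omega^1_{\bar\FF}$. By the localization sequence and homotopy invariance \cite[V.6]{We}, the group $K_2(\bar\FF[t,1/p])$ is generated by $K_2(\bar\FF)$ and the symbols $\{1-\zeta t,w\}$, with $\zeta$ a nonzero eigenvalue and $w\in\bar\FF^\times$. By \eqref{forms}, every element of $\Sigma(A)$ has the form
\begin{equation}\label{logforms}
\Big(\sum_\zeta\zeta^n\,dw_\zeta/w_\zeta\Big)_{n\in S},\qquad w_\zeta\in\bar\FF^\times .
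\end{equation}

(2) Here $1\in S$. Choose a transcendence basis of $\FF$ and an element $x$ of it. Let $k$ be the field generated by the other elements, so that $|k|=|\FF|$. For $c\in\Q$, embed $\bar\FF$ over $k(x)$ in the field of Puiseux series in $x-c$ over $\bar k$. The embedding respects the derivation $\partial=d/dx$. Choose $c$ so that no eigenvalue has a pole; this excludes only finitely many values.

Every sum $\sum\zeta\,\partial w_\zeta/w_\zeta$ has a pole of order at most one. So tuples whose coordinates at $n=1$ are $a(x-c)^{-2}dx$, with $a\in k$, are distinct modulo $\Sigma(A)$. This gives $|\FF|$ classes, and there are only $|\FF|$ matrices.

(3) Average \eqref{logforms} with its complex conjugate. This replaces $w_\zeta$ by a square root of $w_\zeta\overline{w_{\bar\zeta}}$, and the roots can be chosen compatibly with conjugation. So $\Sigma(A)$ lies in the stated group.

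Conversely, take a tuple in that group, and let $m_\zeta$ be the multiplicity of $\zeta$. Choose $v_\zeta$ with $v_\zeta^{-m_\zeta}=\pm w_\zeta$ and $v_{\bar\zeta}=\overline{v_\zeta}$. Let $g$ act as $v_\zeta$ on the generalized eigenspace of $\zeta$, and as $1$ on that of $0$. Then $g$ is real and commutes with $A$. A lift $u\in\St(\R)$ of $g\oplus g^{-1}$ gives a loop $(u,u^{-1})$ at $I-tA$. Its class is unchanged by a change of basis over $\C$. By \eqref{scalar} it is $\prod\{v_\zeta,(1-\zeta t)^{m_\zeta}\}$, which by \eqref{forms} is the given tuple.
\end{proof}

\section{Reflections on the zero trace case}

Boyle and Schmieding \cite{BS1} asked for insight into the part that vanishing traces play in the refinement of SE by SSE over $\Z_+$. Over a dense subring, Theorem \ref{main} separates the refinement into two layers. The first is a quotient of $\mathrm{NK}_1(\rr)$, and is already visible over the ring. The second is $\Gamma_S(\rr)/\Sigma(B)$. Positivity contributes to it only through the finite set $S$.

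One can see informally why differentials appear. If $U,V\ge0$ and $\tr UV=0$, then for each $i,j$ one of $U_{ij}$ and $V_{ji}$ is zero. So $\tr(V\,dU)=0$. Factorizations with entries of both signs obey no such constraint.

We have not treated $\rr=\Z$ or reducible matrices, and we give no bounds on sizes or lags. For rings not containing $\Q$, it would be good to describe $\Gamma_S(\rr)$ by differential forms. We expect it to be the group $\mathbb W_S\Omega^1_\rr$ of big de Rham--Witt forms, but have not proved this.

\end{document}
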